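\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{The sharp rate of rank deficiency for discrete random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
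Let $M_n$ be an $n\times n$ matrix with i.i.d.\ entries from a fixed finitely supported real distribution. We determine $\PP[\corank M_n\ge k]$ up to a factor $e^{o(kn)}$, uniformly over all $1\le k<n$. For random bits or signs it is $(1/2+o(1))^{kn}$. For fixed $k$, we determine it up to a factor $1+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Write $M_n(\xi)$ for the $n\times n$ matrix whose entries are independent copies of a real random variable $\xi$. When $\xi$ is discrete, one expects a loss of rank to have an obvious cause, such as a vanishing or repeated row. For singularity this is now well understood. Following work of Koml\'os \cite{Kom} and the exponential bounds of \cite{KKS,TV,BVW}, Tikhomirov \cite{Tik} proved that a matrix of random bits or signs is singular with probability $(1/2+o(1))^n$. Asymptotics up to a factor $1+o(1)$ were found by Jain, Sah, and Sawhney \cite{JSS21} for finitely supported $\xi$ that are not uniform on their support, and recently by Hu, Song, and Wu \cite{HSW} for those that are.

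Less is known about larger corank. For fixed $k$ and $p\in(0,1/2]$, Jain, Sah, and Sawhney \cite{JSS22} proved that
\begin{equation}\label{eq:ber}
\PP[\corank M_n(\operatorname{Ber}(p))\ge k]=(1-p+o(1))^{kn},
\end{equation}
and Song and Wang \cite{SW} extended this to $k=o(\sqrt{\log n})$. Beyond that range, the known upper bounds have the form $e^{-ckn}$. Such bounds are due to Rudelson \cite{Rud} for $k\le c\sqrt n$, to Hunter, Kwan, Sauermann, and Sawhney \cite{HKSS} for random signs and all $k$, and to Polavarapu \cite{Pol} for general independent entries. It is conjectured in \cite{HKSS} that the answer for random signs is $(1/2+o(1))^{kn}$ for all $k$.

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$ and put
\[\beta_k=\max\{\PP[\xi=0]^k,\ \PP[\xi_1=\dots=\xi_{k+1}]\}.\]
Since $k$ zero rows, or $k+1$ equal rows, force corank at least $k$, that event has probability at least $\beta_k^n$ whenever $k<n$. It is conjectured in \cite[Conjecture~1.2]{JSS22} that this gives the correct exponential rate for every fixed $k$ and finitely supported $\xi$. Our main result proves both conjectures.

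\begin{theorem}\label{thm:main}
Fix a nonconstant, finitely supported real random variable $\xi$ and $\eps>0$. For $n\ge n_{\ref{thm:main}}(\xi,\eps)$ and all $1\le k<n$,
\[\beta_k^n\le\PP[\corank M_n(\xi)\ge k]\le e^{\eps kn}\beta_k^n.\]
\end{theorem}

\begin{remark}
We have $\beta_k=2^{-k}$ for random signs, and $\beta_k=(1-p)^k$ for $\operatorname{Ber}(p)$ with $p\le1/2$. Thus \eqref{eq:ber} holds uniformly in $k$. Proposition~\ref{prop:linear} also shows that there are $2^{(1+o(1))rn}$ matrices in $\{0,1\}^{n\times n}$ of real rank at most $r$, whenever $r\to\infty$ with $r\le n$.
\end{remark}

For fixed $k$ we can identify the leading term. Let $\sigma=2$ if $\xi$ and $-\xi$ have the same distribution, and $\sigma=1$ otherwise.

\begin{theorem}\label{thm:fixed}
Fix $\xi$ as above and $k\ge1$. If $\xi$ is not uniform on its support, then
\[\PP[\corank M_n(\xi)\ge k]=(2+o(1))\bigg(\binom nk\PP[\xi=0]^{kn}+\sigma^k\binom n{k+1}\PP[\xi_1=\dots=\xi_{k+1}]^n\bigg).\]
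If $\xi$ is uniform on $q$ points, then
\[\PP[\corank M_n(\xi)\ge k]=(2+o(1))\,\frac1{k!}\Big(\frac{\sigma n^2}2\Big)^kq^{-kn}.\]
\end{theorem}

The case $k=1$ is the content of \cite{JSS21,HSW}. The arXiv version of \cite{JSS22} also makes a stronger conjecture: that the leading term comes from $t$ zero rows together with $k-t+1$ rows equal up to sign, or from the same pattern of columns. Theorem~\ref{thm:fixed} confirms this for nonuniform $\xi$. It refutes it for uniform $\xi$ and $k\ge2$, where $k$ disjoint pairs of rows or columns are more likely by a factor of order $n^{k-1}$. The upper bound in the uniform case of Theorem~\ref{thm:fixed} uses a theorem from the preprint \cite{HSW}; nothing else here depends on that work. We do not obtain $1+o(1)$ asymptotics for growing $k$.

\subsection{Notation}
For vectors, $|\cdot|$ is the Euclidean norm. For matrices, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ are the operator and Hilbert--Schmidt norms. Given a set $I$ of indices, $y_I$ is the restriction of a vector $y$ to $I$, and $Z_I$ consists of the rows of $Z$ indexed by $I$. We write $M=M_n(\xi)$, and $x$ always denotes a vector of independent copies of $\xi$. All constants may depend on $\xi$. We assume throughout that $\eps$ is small in terms of $\xi$ and that $n$ is large in terms of all fixed parameters.

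\section{Proof of Theorem \ref{thm:main}}

\subsection{Preliminaries}
Let $S$ be the support of $\xi$ and let $\mu(z)=\PP[\xi=z]$. Rescaling $\xi$, we may assume that two points of $S$ are at distance exactly $1$. Put
\[B=\max\big(1,\max_{a\in S}|a|\big),\quad \mu_*=\min_{a\in S}\mu(a),\quad\lambda=-\log\max_{a\in S}\mu(a),\quad H=-\EE\log\mu(\xi)\ge\lambda.\]
Then $\beta_k=\max\{\mu(0)^k,\EE\mu(\xi)^k\}$, and we set $\beta_0=1$. From this formula and Jensen's inequality, for $k\ge1$ and $0\le j\le k$,
\begin{equation}\label{eq:beta}
e^{-\lambda(k+1)}\le\beta_k\le e^{-\lambda k},\qquad\beta_{k+1}\le e^{-\lambda}\beta_k,\qquad\beta_j\le\beta_k^{j/k},\qquad e^{-H}\le\beta_k^{1/k}.
\end{equation}

Call a subspace of $\RR^m$ \emph{elementary} if it is defined by equations of the form $z_i=0$ or $z_i=\pm z_{i'}$.

\begin{lemma}\label{lem:atom}
If $V\subseteq\RR^m$ is a linear subspace of codimension $j\ge1$, then $\PP[x\in V]\le\beta_j$. If $V$ is not elementary, then $\PP[x\in V]\le(1-c_j)\beta_j$, where $c_j>0$ depends only on $\xi$ and $j$.
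\end{lemma}
\begin{proof}
After permuting coordinates, $V=\{(y,\phi_1(y),\dots,\phi_j(y))\}$ for linear forms $\phi_i$. Taking $y$ to have i.i.d.\ entries, H\"older's inequality gives
\[\PP[x\in V]=\EE\prod_{i}\mu(\phi_i(y))\le\prod_i\big(\EE\mu(\phi_i(y))^j\big)^{1/j}.\]
If $\phi_i=0$, the $i$th expectation is $\mu(0)^j$. Otherwise, condition on all variables but one that occurs in $\phi_i$. The expectation becomes an average of sums $\Psi(u,v)=\sum_a\mu(a)\mu(ua+v)^j$ with a fixed $u\ne0$. By H\"older's inequality $\Psi\le\sum_a\mu(a)^{j+1}$, which proves the first claim.

The function $\Psi$ takes finitely many values, and it attains this upper bound only if $a\mapsto ua+v$ permutes $S$. That forces $u=\pm1$ and determines $v$ from $u$. If $V$ is not elementary, then some $\phi_i$ either has a single nonzero coefficient $u\ne\pm1$, or involves at least two variables. In the latter case $v$ takes any given value with probability at most $e^{-\lambda}$. In both cases the $i$th expectation is at most a constant less than $1$ times $\beta_j$.
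\end{proof}

The same parametrization gives Odlyzko's bound \cite{Odl}: over any field containing $S$, an affine subspace of codimension $j$ has probability at most $e^{-\lambda j}$.

\begin{definition}
A unit vector $u\in\RR^n$ is \emph{$\delta$-compressible} if $\|u\|_1\le\delta\sqrt n$, and \emph{$\delta$-incompressible} otherwise. A subspace is $\delta$-incompressible if all its unit vectors are. The set of \emph{typical} vectors is
\[\mc T=\{z\in S^n:\PP[x=z]\le e^{-(H-\eps)n}\}.\]
A subspace $V\subseteq\RR^n$ is \emph{thin} if $\PP[x\in\mc T\cap V]\le e^{-(H-4\eps)n}$.
\end{definition}

By Hoeffding's inequality and a union bound, there is $c_0=c_0(\eps)>0$ such that for all $m$,
\begin{equation}\label{eq:atypical}
\PP[M\text{ has at least }m\text{ atypical rows}]\le e^{-c_0mn}.
\end{equation}

\subsection{Overview of the proof}
We now deduce Theorem~\ref{thm:main} from Propositions \ref{prop:comp}, \ref{prop:structure}, and \ref{prop:linear}, each of which is stated and proved in its own subsection below. As in \cite{JSS22}, the first two treat compressible and incompressible kernels. The third treats corank proportional to $n$.

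\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove that, for all $1\le k\le n$,
\begin{equation}\label{eq:goal}
\PP[\corank M=k]\le\beta_k^n\exp\big(O(\eps\log(1/\eps))kn\big).
\end{equation}
Indeed, we may then sum over coranks using $\beta_{k+1}\le e^{-\lambda}\beta_k$ and rescale $\eps$. Take $\delta$ from Proposition~\ref{prop:comp}, and let $c\in(0,\eps)$ be small in terms of $\eps$ and $\delta$. For $k\ge cn$, \eqref{eq:goal} follows from Proposition~\ref{prop:linear}, applied with $c\eps$ in place of $\eps$. So let $k<cn$, put $\ell=\lceil\eps k\rceil$, and suppose that $\corank M=k$.

Suppose first that neither $\ker M$ nor $\ker M^T$ has a $\delta$-incompressible subspace of dimension $\ell$. In either kernel, the orthogonal complement of a maximal orthonormal family of compressible vectors is incompressible, so the family has at least $k-\ell+1$ members. By Proposition~\ref{prop:comp}, this has probability at most $e^{-2(\lambda-\eps)kn}$ if $k\le1/\eps$, and at most $e^{-(\lambda-\eps)(1-\eps)kn}$ if $k>1/\eps$. Both bounds are $\beta_k^ne^{O(\eps)kn}$ or smaller, since $\beta_k\ge e^{-\lambda(k+1)}$.

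At the cost of a factor $2$, we may therefore assume that $\ker M$ has such a subspace. Apply Proposition~\ref{prop:structure} with $K=2\lambda/\eps$, and \eqref{eq:atypical}. Outside an event of probability $2e^{-2\lambda kn}\le2\beta_k^n$, the row space is thin and the set $\mc A$ of atypical rows has size at most $\eps n$. Let $M_{\mc A}$ have rank $|\mc A|-j$. Extend a basis of its rows to a basis of the row space, using rows of $M$. This leaves a set $\mc D$ of $k-j$ unused rows outside $\mc A$, and:
\begin{enumerate}
\item[(a)] the column space of $M_{\mc A}$ has codimension $j$ in $\RR^{\mc A}$;
\item[(b)] the span $V$ of the rows outside $\mc D$ is thin, and the rows in $\mc D$ lie in $\mc T\cap V$.
\end{enumerate}
Fix disjoint sets $\mc A,\mc D$ of size at most $\eps n$ with $|\mc D|=k-j$. In (a), at most $\eps n$ columns span the column space, and by Lemma~\ref{lem:atom} each remaining column lies in their span with conditional probability at most $\beta_j$. For (b), we condition on the rows outside $\mc D$, which determine (a). The choices of $\mc A$, $\mc D$, and the spanning columns number $e^{O(\eps\log(1/\eps))n}$. Thus the total probability is at most
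\begin{equation}\label{eq:count}
e^{O(\eps\log(1/\eps))n}\sum_{j=0}^k\beta_j^{(1-\eps)n}e^{-(H-4\eps)(k-j)n}.
\end{equation}
By \eqref{eq:beta}, this gives \eqref{eq:goal}.
\end{proof}

\subsection{Compressible vectors}

\begin{proposition}\label{prop:comp}
There is $\delta=\delta(\eps)\in(0,1)$ such that, for all $1\le s\le n$, the probability that $\ker M$ contains $s$ orthonormal $\delta$-compressible vectors is at most $e^{-(\lambda-\eps)sn}$. If $s\le1/\eps$, the probability that both $\ker M$ and $\ker M^T$ do so is at most $e^{-2(\lambda-\eps)sn}$.
\end{proposition}

We need a robust form of Odlyzko's bound. For Bernoulli variables, an estimate of this kind was proved in \cite{SW} by a different argument.

\begin{lemma}\label{lem:ball}
There is $T=T(\eps)$ such that $\EE e^{-T|Px|^2}\le e^{-(\lambda-\eps)s}$ for every orthogonal projection $P$ of rank $s$.
\end{lemma}
\begin{proof}
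Let $m=\EE\xi$ and $a=\eps/(8B^2)$. For $d\ge a$ define
\[\psi(d)=\sup_{z\in\RR}\EE\exp\big(a(\xi-m)^2-d(\xi-z)^2\big).\]
As $d\to\infty$, only the atom nearest to $z$ contributes. So there is $d_0$ with $\psi(d)\le e^{-(\lambda-\eps)}$ for $d\ge d_0$.

For $a\le d\le d_0$, write the expectation as $\EE[w_z(\xi)e^{-(d-a)(\xi-z)^2}]$, where
\[w_z(\xi)=\exp\big(2a(z-m)(\xi-m)-a(z-m)^2\big).\]
Hoeffding's lemma gives $\EE w_z(\xi)\le1$. If $\dist(z,S)\ge1/2$, the expectation is at most $e^{-(d-a)/4}$. Otherwise $z$ is bounded, and some atom $b$ has $|b-z|\ge1/2$ and $\mu(b)w_z(b)\ge c'>0$. The expectation is then at most $1-c'(1-e^{-(d-a)/4})$. Hence $\psi(d)\le e^{-c''(d-a)}$ on $[a,d_0]$, for some $c''>0$. If $T$ is large enough, the two bounds together give
\begin{equation}\label{eq:psi}
\log\psi(d)\le-(\lambda-\eps)\frac{\log(d/a)}{\log(1+T/a)}\qquad(a\le d\le a+T).
\end{equation}

Completing squares successively in $x_n,x_{n-1},\dots,x_1$, we get
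\[a\sum_i(x_i-m)^2+T|Px|^2\ge\sum_id_i\big(x_i-z_i(x_1,\dots,x_{i-1})\big)^2.\]
Here the $z_i$ are affine functions and the $d_i$ are the pivots of $aI+TP$. Thus $d_i\in[a,a+T]$ and $\prod_i(d_i/a)=(1+T/a)^s$. Integrating out the variables in the same order gives $\EE e^{-T|Px|^2}\le\prod_i\psi(d_i)$, and \eqref{eq:psi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
We use random rounding, as in \cite{Liv,Rud}. Choose $\zeta>0$ small in terms of $\eps$ and $T$, and then $\delta$ small in terms of $\zeta$. Let $U$ be an $n\times s$ matrix with orthonormal compressible columns and $MU=0$. Round its entries, independently and without bias, to adjacent multiples of $\zeta/\sqrt n$. The result $U'$ satisfies
\[\|U'-U\|_{\HS}^2\le\zeta^2s,\qquad\EE\|MU'\|_{\HS}^2\le B^2\zeta^2sn,\qquad\EE\sum_{i,j}|U'_{ij}|\le\delta s\sqrt n.\]
By Markov's inequality, some outcome has $\|MU'\|_{\HS}^2\le3B^2\zeta^2sn$ and lies in the following deterministic set $\mc N$. It consists of the matrices within Hilbert--Schmidt distance $\zeta\sqrt s$ of a matrix with orthonormal columns, for which $(\sqrt n/\zeta)U'$ is integral with entrywise $\ell_1$ norm at most $3\delta sn/\zeta$. For small $\delta$ we have $|\mc N|\le e^{\eps sn}$.

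Each $U'\in\mc N$ has at most $4\zeta^2s$ singular values below $1/2$. So $2|U'^Tx|\ge|Px|$ for a projection $P$ of rank at least $(1-4\zeta^2)s$. By Lemma~\ref{lem:ball} and Markov's inequality, every fixed set $J$ of rows satisfies
\[\PP\big[\|M_JU'\|_{\HS}^2\le3B^2\zeta^2sn\big]\le e^{12TB^2\zeta^2sn}e^{-(\lambda-\eps)(1-4\zeta^2)s|J|}\le e^{-\lambda s|J|+2\eps sn}.\]
A union bound with $J=[n]$ proves the first claim, after rescaling $\eps$.

If $s\le1/\eps$, every member of $\mc N$ has at most $\eps n$ nonzero rows. Fix $U',U''\in\mc N$, to approximate the two kernels. Apply the last estimate to $M$ and $U'$, with $J$ the set of zero rows of $U''$. Apply it also to $M^T$ and $U''$, with $J$ the set of zero rows of $U'$. These two events involve disjoint sets of entries of $M$, so their probabilities multiply. A union bound over $\mc N^2$ and a rescaling of $\eps$ give the second claim.
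\end{proof}

\subsection{Incompressible vectors}

\begin{proposition}\label{prop:structure}
Fix $\delta\in(0,1)$ and $K>0$. There is $c=c(\eps,\delta,K)>0$ such that for each $1\le\ell\le cn$ the following holds with probability at least $1-e^{-K\ell n}$. If $\ker M$ has a $\delta$-incompressible subspace of dimension $\ell$, then the row space of $M$ is thin.
\end{proposition}

The proof is an $\ell$-dimensional version of Tikhomirov's inversion of randomness \cite{Tik}. The lack of such a version is identified in \cite{SW} as the obstacle to larger $k$. We dilate a basis of the incompressible subspace until we meet either excess concentration or $\ell$ independent near-integer vectors. Both outcomes are very rare for a Gaussian matrix, and a first moment argument transfers this to $\ker M$. Near-integer vectors play the role of the least common denominator of \cite{RV}, and our way of selecting them is a variant of the almost orthogonal systems of \cite{Rud}. High moments and Fourier analysis are also combined, in dimension one, in \cite{HSW}.

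For an $n\times\ell$ matrix $Z$, define
\[\rho(Z)=\EE\big[\mathbf 1_{\mc T}(x)e^{-|Z^Tx|^2}\big].\]
A \emph{frame} is an $n\times\ell$ matrix $Z_0$ with orthogonal columns of length at least $1$, such that the product $v(Z_0)$ of these lengths is at most $e^{Hn}$. Its \emph{scale} is the matrix $D=\operatorname{diag}(N_1,\dots,N_\ell)$ obtained by rounding the lengths down to powers of $2$. We write $N=\det D$, so that $N\le v(Z_0)\le2^\ell N$. Let $\gamma_D$ be the law of an $n\times\ell$ matrix with independent centered Gaussian entries, of variance $N_j^2/n$ in column $j$.

Let $W$ be an $n\times\ell$ matrix with independent centered Gaussian entries of variance $1/(144B^2n)$. We claim that for every frame $Z_0$, with probability at least $1/2$ the matrix $Z=Z_0+W$ satisfies
\begin{equation}\label{eq:perturb}
\|W\|\le1/4,\qquad\|ZD^{-1}\|\le3,\qquad\rho(Z/2)\ge e^{-\ell}\rho(Z_0).
\end{equation}
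The first bound is the standard estimate for the norm of a Gaussian matrix, and it implies the second. For the third, Jensen's inequality gives $\rho(Z/2)\ge\rho(Z_0)\exp(-\widetilde\EE|W^Tx|^2)$. Here $\widetilde\EE$ averages over $x$ with weight proportional to $\mathbf 1_{\mc T}(x)e^{-|Z_0^Tx|^2}$. Since $\EE_W|W^Tx|^2\le\ell/144$ for every $x\in S^n$, Markov's inequality applies.

\begin{lemma}\label{lem:transfer}
Given $K>0$ and $L\ge1$, there is $K'=K'(\eps,K,L)$ with the following property. Let $1\le\ell\le n$. For each scale $D$, let $\mc E_D\subseteq\{Z:\|ZD^{-1}\|\le3\}$ satisfy $\gamma_D(\mc E_D)\le e^{-K'\ell n}$. Then with probability at least $1-e^{-K\ell n}$ there is no frame $Z_0$, of any scale $D$, such that
\[MZ_0=0,\qquad\rho(Z_0)v(Z_0)\le L^\ell,\qquad\PP_W[Z_0+W\in\mc E_D]\ge1/2.\]
\end{lemma}
\begin{proof}
By \eqref{eq:atypical}, there is $K_1=K_1(\eps,K)$ such that, outside an event of probability $e^{-2K\ell n}$, the set $J$ of typical rows has size at least $n-K_1\ell$. Suppose that this holds and that $Z_0$ exists, and put $Z=Z_0+W$. Then $\EE_W\|MZ\|_{\HS}^2\le\ell n/144$. Also $\EE_W\rho(2Z)\le\rho(Z_0)$, because a Gaussian vector $w$ with covariance $sI$, $s\le1/144$, satisfies
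\[\EE e^{-4|y+w|^2}\le e^{-4|y|^2/(1+8s)}\le e^{-|y|^2}.\]
So with probability at least $1/3$ we have $4\|MZ\|_{\HS}^2\le\ell n$ and
\[Z\in\mc G_D:=\{Z\in\mc E_D:\rho(2Z)\le10L^\ell/N\}.\]
On $\mc E_D$, the density of $Z_0+W$ with respect to $\gamma_D$ is at most $(12Be^{9/2})^{\ell n}N^n$. Writing $M_i$ for the rows of $M$, we conclude that
\[1\le C^{\ell n}N^n\int_{\mc G_D}\prod_{i\in J}\mathbf 1_{\mc T}(M_i)e^{-4|Z^TM_i|^2}\,d\gamma_D(Z).\]
For fixed $D$ and $J$, the expectation of the right side over $M$ is at most
\[C^{\ell n}N^n(10L^\ell/N)^{|J|}e^{-K'\ell n}\le\big(10CLe^{HK_1-K'}\big)^{\ell n}.\]
There are at most $2^n(2Hn+1)^\ell$ pairs $(D,J)$, so Markov's inequality finishes the proof.
\end{proof}

The next lemma bounds concentration with a very small failure probability, but with a constant that depends on that probability.

\begin{lemma}\label{lem:moment}
Given $\eps',K>0$, there is $R\ge1$ with the following property. Let $\Lambda\subseteq[n]$, let $\nu$ be a measure on $S^\Lambda$ of mass at most $1$ with all atoms at most $a$, and let $F\colon\RR^\ell\to[0,1]$ be measurable. For $Z\sim\gamma_D$, with probability at least $1-e^{-K\ell n}$,
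\[\int F(Z_\Lambda^Tz)\,d\nu(z)\le R^\ell\big(\|F\|_1/N+ae^{\eps'n}\big).\]
\end{lemma}
\begin{proof}
If $\eta>0$ is small, then at most $e^{\eps'n}$ points of $S^\Lambda$ lie within $\eta\sqrt n$ of any given subspace of dimension at most $\eta n$. Indeed, their projections onto it are covered by $(3B/\eta)^{\eta n}$ balls of radius $\eta\sqrt n$, and two points associated with the same ball differ in $O(\eta^2n)$ coordinates.

Let $t=\lceil\eta n\rceil$ and fix $z_1,\dots,z_t\in S^\Lambda$. Suppose that $z_i$ is farther than $\eta\sqrt n$ from the span of its predecessors. Then, given $Z_\Lambda^Tz_1,\dots,Z_\Lambda^Tz_{i-1}$, the vector $Z_\Lambda^Tz_i$ is Gaussian with density at most $\eta^{-\ell}/N$. So the conditional mean of $F(Z_\Lambda^Tz_i)$ is at most $\eta^{-\ell}\|F\|_1/N$. For the other indices we use $F\le1$. Integrating over $z_t,\dots,z_1$ in turn gives
\[\EE_Z\Big(\int F(Z_\Lambda^Tz)\,d\nu(z)\Big)^t\le\big(\eta^{-\ell}\|F\|_1/N+ae^{\eps'n}\big)^t.\]
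Now apply Markov's inequality, with $R=e^{K/\eta}/\eta$.
\end{proof}

Fix $\alpha\in(0,1/4)$ with $\mu_*^{-3\alpha}\le e^\eps$. From now on $I\subseteq[n]$ has size $\lceil\alpha n\rceil$, and $\tau=\sqrt{A\ell}$ for a large constant $A$. The point of the following lemma is that $L$ does not depend on $K$.

\begin{lemma}\label{lem:smooth}
For $\kappa\in(0,1)$ there is $L=L(\kappa)>1/\kappa$ such that, for every $K\ge1$, there are $A,c>0$ with the following property. If $\ell\le cn$ and $N\le e^{(H-3\eps)n}$, then the set of $Z$ satisfying $\|ZD^{-1}\|\le3$, $\rho(Z/2)\ge(L/2e)^\ell/N$, and
\begin{equation}\label{eq:NR}
\dist(Z_I\theta,\ZZ^I)\ge\tfrac12\min(\kappa|D\theta|,\tau)\quad\text{for all }|\theta|\le\tau
\end{equation}
has $\gamma_D$-measure at most $e^{-K\ell n}$.
\end{lemma}
\begin{proof}
Partition $[n]=I\cup J\cup\Lambda$ with $|J|=|I|$. Let $\nu$ be the law of $x_\Lambda$, restricted to its atoms of mass at most $e^{-(H-2\eps)n}$. By the choice of $\alpha$, these include $z_\Lambda$ for every $z\in\mc T$. Define
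\[f(w)=\int e^{-|w+Z_\Lambda^Tz|^2/4}\,d\nu(z),\qquad g(w)=\EE f(w+Z_I^Tx_I),\]
so that $\rho(Z/2)\le\EE g(Z_J^Tx_J)$. Take $R$ from Lemma~\ref{lem:moment} with parameters $\eps'=\min(\eps,\lambda\alpha/2)$ and $2K+H+1$. We will discard two events of measure at most $e^{-2K\ell n}$ each. We then show that no remaining $Z$ satisfies all three conditions.

\emph{Step 1: a crude bound on $f$.} Let $\Pi$ be the box with sides $[-T_j,T_j]$, where $T_j=\lceil3B\sqrt nN_j\rceil$. It contains at most $e^{(H+1)\ell n}$ integer points. For each such point $w'$, apply Lemma~\ref{lem:moment} to $\nu$ and $F=e^{-|w'+\cdot|^2/8}$, and discard the event that some application fails. Note that here $ae^{\eps'n}\le1/N$.

When $\|ZD^{-1}\|\le3$, all the points $-Z_\Lambda^Tz$ lie in $\Pi$, so projecting $w$ onto $\Pi$ can only increase $f(w)$. If $w\in\Pi$ and $w'$ is a nearest integer point, then $e^{-|w+y|^2/4}\le e^{\ell/16}e^{-|w'+y|^2/8}$ for all $y$. Therefore
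\[\|g\|_\infty\le\|f\|_\infty\le e^{\ell/16}R^\ell\big((8\pi)^{\ell/2}+1\big)/N\le(7R)^\ell/N.\]

\emph{Step 2: $g$ is large only on a small set.} We have
\[\widehat g(\theta)=(4\pi)^{\ell/2}e^{-4\pi^2|\theta|^2}\varphi(\theta)\int e^{2\pi i\langle Z_\Lambda\theta,z\rangle}\,d\nu(z),\qquad\varphi(\theta)=\EE e^{2\pi i\langle Z_I\theta,x_I\rangle}.\]
Since two atoms of $\xi$ differ by $1$, we have $|\EE e^{2\pi it\xi}|\le\exp(-\Omega(\dist(t,\ZZ)^2))$. So \eqref{eq:NR} gives a constant $c_1=c_1(\xi)\in(0,1)$ with
\[|\varphi(\theta)|\le\exp\big(-c_1\min(\kappa|D\theta|,\tau)^2\big)\qquad(|\theta|\le\tau).\]
Let $\mc M=\{\theta:|\theta|\le\tau,\ \kappa|D\theta|\le\tau\}$, and let $g_0$ be the inverse Fourier transform of $\widehat g\,\mathbf 1_{\mc M}$. Then
\[\|g_0\|_\infty\le(4\pi)^{\ell/2}\int e^{-c_1\kappa^2|D\theta|^2}\,d\theta=L_0^\ell/N,\qquad L_0:=\frac{2\pi}{\kappa\sqrt{c_1}}.\]
Outside $\mc M$ we have $|\widehat g|\le2^{\ell/2}e^{-c_1\tau^2}|\widehat{f_*}|$, where $f_*\le f$ is defined like $f$ with the kernel $e^{-|\cdot|^2/2}$. By Plancherel's theorem and $\|f\|_1\le(4\pi)^{\ell/2}$,
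\[\|g-g_0\|_2^2\le2^\ell e^{-2c_1A\ell}\|f\|_\infty\|f\|_1\le(56Re^{-2c_1A})^\ell/N.\]
Hence $\mc B=\{w:g(w)>2L_0^\ell/N\}$ satisfies $\vol(\mc B)\le(56Re^{-2c_1A})^\ell N$.

\emph{Step 3: the last block avoids $\mc B$.} The set $\mc B$ is independent of $Z_J$. Conditionally on the other rows of $Z$, apply Lemma~\ref{lem:moment} to $F=\mathbf 1_{\mc B}$ and the law of $x_J$, whose atoms are at most $e^{-\lambda\alpha n}$. Discard the event that it fails. Then
\[N\rho(Z/2)\le2L_0^\ell+(7R^2)^\ell\big((56Re^{-2c_1A})^\ell+e^{-\lambda\alpha n/2}\big)\le4L_0^\ell,\]
provided that $A$ is large and $c$ is small in terms of $R$ and $\alpha$. This proves the lemma with $L=30L_0$.
\end{proof}

\begin{lemma}\label{lem:resonant}
Given $A,K,\delta>0$, there is $c>0$ with the following property. Let $\ell\le cn$ and $N\le e^{Hn}$, and put
\[\Theta_j=\{\theta\in\RR^j\times\{0\}^{\ell-j}:|\theta|\le3\tau,\ N_j\theta_j\ge\delta\sqrt n/32\}.\]
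Consider the set of $Z$ with $\|ZD^{-1}\|\le3$ such that, for every $j\le\ell$, some $\theta\in\Theta_j$ has $\dist(Z_I\theta,\ZZ^I)\le2\tau$. This set has $\gamma_D$-measure at most $e^{-K\ell n}$.
\end{lemma}
\begin{proof}
Take a maximal $(\tau/3)$-separated subset of $\Theta_j$ in the norm $|D\theta|$. Since every $N_i\ge1$, a volume comparison bounds its size by $24^\ell N$. We may take $\theta$ from this subset if we replace $2\tau$ by $3\tau$.

Fix such a $\theta$ and condition on the first $j-1$ columns of $Z$. The coordinates of $Z_I\theta$ are then independent Gaussians with standard deviation at least $\delta/32$. If $\dist(Z_I\theta,\ZZ^I)\le3\tau$, at least half of them are within $3\tau\sqrt{2/|I|}\le5\sqrt{Ac/\alpha}$ of an integer. For small $c$, this has probability at most $2^n(C_\delta\sqrt{Ac/\alpha})^{\alpha n/2}$. Exposing the columns in order, we bound the measure of the set by
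\[\big(24^\ell N\,2^n(C_\delta\sqrt{Ac/\alpha})^{\alpha n/2}\big)^\ell,\]
which is at most $e^{-K\ell n}$ when $c$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
We choose the constants in the following order. Put $\kappa=\delta^2\sqrt\alpha/32$. Take $L$ from Lemma~\ref{lem:smooth} and $K'\ge1$ from Lemma~\ref{lem:transfer}. Take $A$ from Lemma~\ref{lem:smooth} with parameter $K'+1$, and finally take $c$ small. If $N\le e^{(H-3\eps)n}$, let $\mc E_D$ be the union over $I$ of the sets in Lemmas \ref{lem:smooth} and \ref{lem:resonant}, both with parameter $K'+1$. Otherwise let $\mc E_D=\emptyset$. Then $\gamma_D(\mc E_D)\le e^{-K'\ell n}$, so we may assume that the conclusion of Lemma~\ref{lem:transfer} holds. Let $E\subseteq\ker M$ be $\delta$-incompressible of dimension $\ell$.

\emph{Step 1: choosing $I$.} Let $u\in E$ be a unit vector. Call $i$ \emph{moderate} if $\delta/4\le\sqrt n|u_i|\le4/\delta$. The other coordinates contribute at most $\delta\sqrt n/2$ to $\|u\|_1$, so at least $\delta^2n/8$ coordinates are moderate. A uniformly random $I$ contains at least $\alpha\delta^2n/16$ of them, except with probability exponentially small in $n$. As $\ell\le cn$, a single $I$ does so for all $u$ in a $\kappa$-net of the unit sphere of $E$.

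Put $r_0=\delta\sqrt n/8$. For $u$ in the net and $0\le s\le r_0$, the moderate coordinates of $su$ have absolute value at most $1/2$. So $\dist(su_I,\ZZ^I)\ge2\kappa s$. It follows that
\begin{equation}\label{eq:short}
\dist(y_I,\ZZ^I)\ge\kappa|y|\quad\text{for all }y\in E\text{ with }|y|\le r_0.
\end{equation}

\emph{Step 2: choosing a basis.} Call $y\in E$ \emph{resonant} if $|y|\ge r_0$ and $\dist(y_I,\ZZ^I)\le\tau$. By Dirichlet's approximation theorem, every line through $0$ in $E$ contains a resonant vector. For $j=1,\dots,\ell$, let $y_j$ be a shortest resonant vector subject to
\begin{equation}\label{eq:cylinder}
\sum_{i<j}\langle y,e_i\rangle^2/a_i^2\le1.
\end{equation}
Then put $a_j=|y_j|/2$, and let $e_j$ be the normalized component of $y_j$ orthogonal to $e_1,\dots,e_{j-1}$. The constraints become stronger with $j$, so $r_0/2\le a_1\le\dots\le a_j$. The projection of $y_j$ onto the span of $e_1,\dots,e_{j-1}$ thus has length at most $a_j$. Hence $e_j$ is well defined and
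\begin{equation}\label{eq:triangular}
\sqrt3\,a_j\le\langle y_j,e_j\rangle\le2a_j.
\end{equation}
The ellipsoid $\{y\in E:\sum_{i\le\ell}\langle y,e_i\rangle^2/a_i^2\le1\}$ contains no resonant vector. Indeed, its points satisfy \eqref{eq:cylinder} for $j=\ell$ and have length at most $a_\ell<|y_\ell|$.

\emph{Step 3: dilating.} Since $c$ is small, $\tau/\kappa\le a_1$. For $t\in[\tau/\kappa,a_\ell]$, let $Z(t)$ have columns $\min(a_j,t)e_j/\tau$. These have length at least $1/\kappa$. If $|\theta|\le\tau$, then $Z(t)\theta$ lies in the ellipsoid and so is not resonant. With \eqref{eq:short}, this gives
\begin{equation}\label{eq:NR0}
\dist(Z(t)_I\theta,\ZZ^I)\ge\min(\kappa|Z(t)\theta|,\tau)\ge|\theta|\qquad(|\theta|\le\tau).
\end{equation}
Consider the inequalities
\[v(Z(t))\le e^{(H-3\eps)n},\qquad\rho(Z(t))v(Z(t))\le L^\ell.\]
Both hold at $t=\tau/\kappa$, where $v(Z(t))=\kappa^{-\ell}$. Take the largest $t\le a_\ell$ at which both hold, and let $Z_0=Z(t)$. This is a frame; let $D$ be its scale. By continuity, either one of the inequalities is an equality or $t=a_\ell$. Let $Z=Z_0+W$ satisfy \eqref{eq:perturb}.

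If the second inequality is an equality, then $\rho(Z/2)\ge(L/2e)^\ell/N$. Moreover \eqref{eq:NR0} and $\|W\|\le1/4$ imply \eqref{eq:NR}. So $Z$ lies in the set of Lemma~\ref{lem:smooth}.

If $t=a_\ell$, then $y_j=Z_0\theta^{(j)}$, where $\theta^{(j)}_i=\tau\langle y_j,e_i\rangle/a_i$. By \eqref{eq:cylinder} and \eqref{eq:triangular}, we have $|\theta^{(j)}|\le\sqrt5\,\tau$ and $N_j\theta^{(j)}_j\ge a_j/2\ge\delta\sqrt n/32$. Thus $\theta^{(j)}\in\Theta_j$, and $\dist(Z_I\theta^{(j)},\ZZ^I)\le\tau+3\tau/4$. So $Z$ lies in the set of Lemma~\ref{lem:resonant}.

In both cases $\PP_W[Z_0+W\in\mc E_D]\ge1/2$, which we have excluded. Therefore $v(Z_0)=e^{(H-3\eps)n}$. The row space $V$ of $M$ is orthogonal to the columns of $Z_0$, so
\[\PP[x\in\mc T\cap V]\le\rho(Z_0)\le L^\ell e^{-(H-3\eps)n}\le e^{-(H-4\eps)n}.\qedhere\]
\end{proof}

\subsection{Linear corank}

\begin{proposition}\label{prop:linear}
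There is $C=C(\eps)$ such that, for all $0\le k\le n$,
\[\PP[\corank M\ge k]\le\exp\big(-\lambda kn+\eps(n-k)n+Cn\big).\]
\end{proposition}

We reduce modulo a large fixed prime $p$, and use three results.
\begin{itemize}
\item (Vu--Wood--Wood \cite{VWW}.) For infinitely many primes $p$ there is a ring homomorphism $\ZZ[S]\to\FF_p$ that is injective on $S$.
\item (Balog--Szemer\'edi--Gowers; see \cite[Section~2.5]{TVbook}.) If $Q\ge2$ and a finite subset $X$ of an abelian group has at least $|X|^3/Q$ additive quadruples, then some $X'\subseteq X$ has $|X'|\ge Q^{-O(1)}|X|$ and $|X'+X'|\le Q^{O(1)}|X'|$.
\item (Gowers--Green--Manners--Tao \cite[Theorem~1.1]{GGMT}.) If $X\subseteq\FF_p^r$ is nonempty and $|X+X|\le Q|X|$, then $X$ is covered by $(2Q)^{O_p(1)}$ cosets of a subspace of size at most $|X|$.
\end{itemize}
The last two imply the following form of approximate duality. The argument is that of Ben-Sasson, Lovett, and Ron-Zewi \cite{BLR} (see also \cite{BDL}); we include it because we need arbitrary distributions. Write $e_p(t)=e^{2\pi it/p}$.

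\begin{lemma}\label{lem:duality}
Fix a prime $p$ and $\eta\in(0,1)$, and let $r$ be large in terms of $p,\eta,\eps$. Let $u,w$ be random vectors in $\FF_p^r$, and put $b(z)=|\EE e_p(u\cdot z)|$. If $b(w)\ge\eta$ almost surely, then some subspace $V$ satisfies
\[\max_z\PP[w\in z+V]\cdot\max_z\PP[u\in z+V^\perp]\ge e^{-\eps r}.\]
\end{lemma}
\begin{proof}
Let $T$ be a large integer, and let $C$ be large in terms of $p,\eta,T$. Put $\eta_0=\eta$, $\eta_{i+1}=\eta_i^2/2$, $\Gamma_i=\{z:b(z)\ge\eta_i\}$, and $w_0=w$. Suppose that $\PP[w_i\in\Gamma_i]\ge\eta_i$. Discard the points of mass below $\eta_ip^{-r}/2$ and pigeonhole dyadically. This gives a nonempty $X_i\subseteq\Gamma_i$ with
\begin{equation}\label{eq:flat}
\PP[w_i=z]\ge\frac1{Cr|X_i|}\quad\text{for all }z\in X_i.
\end{equation}
Let $w_{i+1}$ be the difference of two independent uniform elements of $X_i$. For suitable unimodular $\omega_z$, the Cauchy--Schwarz inequality gives
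\[\eta_i^2\le\big|\EE_u\EE_{z\in X_i}\omega_ze_p(u\cdot z)\big|^2\le\EE_u\big|\EE_{z\in X_i}\omega_ze_p(u\cdot z)\big|^2\le\EE b(w_{i+1}).\]
So $\PP[w_{i+1}\in\Gamma_{i+1}]\ge\eta_{i+1}$, and we can construct $X_0,\dots,X_T$.

Some $i<T$ has $|X_{i+1}|\le p^{r/T}|X_i|$. By \eqref{eq:flat} for $i+1$, the set $X_i$ has at least $|X_i|^3/Q$ additive quadruples, where $Q=(Cr)^2p^{r/T}$. The quoted theorems give a subspace $V$ with $|V|\le|X_i|$, and a coset $z_0+V$ containing at least $Q^{-C_p}|X_i|$ points of $X_i$. Here $C_p$ depends only on $p$. With $u'$ an independent copy of $u$,
\[\eta_T^2Q^{-C_p}|V|\le\sum_{z\in z_0+V}b(z)^2\le|V|\,\PP[u-u'\in V^\perp]\le|V|\max_z\PP[u\in z+V^\perp].\]
If a coset of $V$ contains a fraction $m$ of $X_j$, then it contains $w_j$ with probability at least $m/(Cr)$, by \eqref{eq:flat}. For $j\ge1$, it follows that some coset contains a fraction at least $m/(Cr)$ of $X_{j-1}$. Descending from $j=i$ gives $\max_z\PP[w\in z+V]\ge(Cr)^{-T}Q^{-C_p}$. The product in the statement is thus at least $r^{-O_{p,\eta,T}(1)}p^{-2C_pr/T}$, which suffices when $T$ is large.
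\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Choose $p$ as in \cite{VWW} and so large that $(2|S|/p)^\eps<\mu_*$. Regard $S$ as a subset of $\FF_p$. Reduction modulo $p$ cannot increase the rank, and the claimed bound decreases with $k$. It therefore suffices to prove it for the event that the rank over $\FF_p$ is exactly $r=n-k$.

At the cost of a factor $4^n$, we may assume that the top left $r\times r$ block $G$ is invertible, and we condition on it. Let $u_1,\dots,u_k\in S^r$ be the rows below $G$, and let $y_1,\dots,y_k\in S^r$ be the columns to its right. The bottom right block must equal $(u_i^TG^{-1}y_j)_{i,j}$. This has conditional probability at most $e^{-\lambda k^2}$, and it requires the event
\[\mc F=\{u_i^TG^{-1}y_j\in S\text{ for all }i,j\}.\]
So it suffices to show that $\PP[\mc F]\le\exp(-\lambda rk+O(\eps)rn+O_\eps(n))$. This is trivial for $r=O_\eps(1)$ or $k=0$, so assume that $r$ is large and $k\ge1$.

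Let $m$ be the law of $x\in S^r$. Given a nonempty $X\subseteq S^r$, let $Y(X)$ be the set of $y\in S^r$ with
\[\PP[x^TG^{-1}y\in S\mid x\in X]>2|S|/p.\]
We claim that
\begin{equation}\label{eq:product}
m(X)\,m(Y(X))\le pe^{-(\lambda-\eps)r}.
\end{equation}
Let $u$ be $x$ conditioned on $X$. By Fourier inversion, each $y\in Y(X)$ has some $t\ne0$ with $|\EE e_p(tu^TG^{-1}y)|\ge1/p$. A single $t$ works on a subset $Y'$ with $m(Y')\ge m(Y(X))/p$. We may assume that $Y'$ is nonempty. Apply Lemma~\ref{lem:duality} to $u$ and $w=tG^{-1}y$, where $y$ has law $m$ conditioned on $Y'$. By Odlyzko's bound,
\[e^{-\eps r}\le\frac{e^{-\lambda(r-\dim V)}}{m(Y')}\cdot\frac{e^{-\lambda\dim V}}{m(X)},\]
which proves \eqref{eq:product}.

Put $X_0=S^r$ and $X_j=\{z\in X_{j-1}:z^TG^{-1}y_j\in S\}$. On $\mc F$, every $u_j$ lies in $X_k$, so $m(X_k)\ge\mu_*^r$. Whenever $y_j\notin Y(X_{j-1})$, we have $m(X_j)\le(2|S|/p)\,m(X_{j-1})$. By the choice of $p$, this happens at most $\eps r$ times. For all other $j$ we have $(u_j,y_j)\in X_{j-1}\times Y(X_{j-1})$. Given the earlier pairs, the probability of this is bounded by \eqref{eq:product}. A union bound over the set of these $j$ gives
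\[\PP[\mc F]\le(2p)^ke^{-(\lambda-\eps)r(k-\eps r)},\]
as required. The proposition follows after rescaling $\eps$.
\end{proof}

\section{Proof of Theorem \ref{thm:fixed}}

\subsection{Uniform distributions}
For uniform $\xi$ we need thinness with polynomial precision. Following \cite{Tik}, call $A_1\times\dots\times A_n\subseteq\ZZ^n$ \emph{$(N,n,K,\delta)$-admissible} if it has at most $(KN)^n$ points, each $A_i$ is symmetric about $0$ with $\max A_i<nN$, and:
\begin{itemize}
\item for $i>\delta n$, $A_i$ is an interval with at least $2N+1$ points;
\item for $i\le\delta n$, $A_i$ is a union of two intervals, has at least $2N$ points, and avoids $[-N,N]$.
\end{itemize}
Write $\mc L(X,t)=\sup_z\PP[|X-z|\le t]$. We use the averaging theorem of Hu, Song, and Wu, with their exponent $D$ equal to $3/2$.

\begin{theorem}[{\cite[Section~2.2]{HSW}}]\label{thm:HSW}
Let $\xi$ be uniform on $q$ points, and fix $\delta\in(0,1]$ and $K\ge1$. There is $L_1$ such that the following holds for every fixed $K''\ge1$ and all large $n$. If $1\le N\le q^n(n+1)^{-3/2}$ is an integer, then in any $(N,n,K,\delta)$-admissible set, the proportion of $Y$ with $\mc L(\langle Y,x\rangle,\sqrt n)\ge L_1/N$ is at most $e^{-K''n}$.
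\end{theorem}

\begin{proposition}\label{prop:uniform}
Let $\xi$ be uniform on $q$ points, and fix $\delta\in(0,1)$ and $K>0$. There is $L=L(\delta)$ such that, with probability at least $1-e^{-Kn}$, every $\delta$-incompressible unit vector $u\in\ker M$ satisfies $\PP[\langle x,u\rangle=0]\le Ln^{3/2}q^{-n}$.
\end{proposition}
\begin{proof}
Here $\mc T=S^n$ and we take $\ell=1$. Let $L>16/\delta$ be large. If $u$ violates the conclusion, then by continuity $t\rho(tu)=L$ for some $t\in[16/\delta,q^nn^{-3/2}]$. The frame $tu$ has scale $N\in[8/\delta,q^nn^{-3/2}]$. By \eqref{eq:perturb}, with probability at least $1/2$ the vector $tu+W$ lies in
\[\mc E_N=\{Z:|Z|\le3N,\ \|Z\|_1\ge\delta N\sqrt n/2,\ \rho(Z/2)\ge L/(2eN)\}.\]
By Lemma~\ref{lem:transfer}, it suffices to show that $\gamma_N(\mc E_N)\le e^{-K'n}$ for every fixed $K'$ and all $N$ in this range.

Let $Y\in\ZZ^n$ be the independent unbiased rounding of $\sqrt nZ$. For $Z\sim\gamma_N$, all atoms of $Y$ are at most $N^{-n}$. For fixed $Z\in\mc E_N$, the Jensen argument used for \eqref{eq:perturb} shows that, with probability at least $1/2$, we have $\EE_xe^{-\langle Y,x\rangle^2/(8n)}\ge e^{-B^2}\rho(Z/2)$. In that case
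\begin{equation}\label{eq:Y}
\mc L(\langle Y,x\rangle,\sqrt n)\ge\Omega(L/N),\qquad|Y|\le4N\sqrt n,\qquad\|Y\|_1\ge\delta Nn/4.
\end{equation}
So $\gamma_N(\mc E_N)$ is at most $2N^{-n}$ times the number of integer vectors satisfying \eqref{eq:Y}.

Put $N'=\lfloor\delta N/8\rfloor\ge\delta N/16$ and $\delta'=\delta^2/1024$. By Cauchy--Schwarz, any such $Y$ has at least $\delta'n$ coordinates of absolute value greater than $N'$. At the cost of a factor $2^n$, assume that these come first. The integers $m_i=\max(2,\lceil|Y_i|/N'\rceil)$ have sum at most $66n/\delta$, so there are at most $2^{66n/\delta}$ possibilities for them. Given the $m_i$, the vector $Y$ lies in the $(N',n,198/\delta,\delta')$-admissible set with factors $\{a:N'<|a|\le m_iN'\}$ for $i\le\delta'n$ and $\{a:|a|\le m_iN'\}$ for $i>\delta'n$. If $L$ is large in terms of $\delta$, Theorem~\ref{thm:HSW} bounds the number of $Y$ by $(C_\delta N)^ne^{-K''n}$. Since $K''$ is arbitrary, we are done.
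\end{proof}

\subsection{The leading term}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Call an event \emph{negligible} if its probability is $o(1)$ times the claimed value, which is at least $\beta_k^n$. Let $\mc H$ be the event that all rows, or all columns, lie in some elementary subspace of codimension $k$. On $\mc H$ the corank is at least $k$.

We first compute $\PP[\mc H]$. An elementary subspace $V$ of codimension $k$ is specified by $t$ vanishing coordinates and $r$ classes of coordinates that agree up to given signs. The classes have sizes $j_i+1\ge2$, with $t+\sum_ij_i=k$. There are $O(n^{k+r})\le O(n^{2k})$ subspaces of each type. All columns lie in two distinct such subspaces with probability at most $\beta_{k+1}^n$, and the same holds for rows. A given row event and a given column event occur together with probability at most $\beta_k^{2(n-2k)}$. Bonferroni's inequalities give
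\[\PP[\mc H]=(2+o(1))\sum_V\PP[x\in V]^n.\]
By H\"older's inequality, $\PP[x\in V]\le\mu(0)^t\prod_i\EE\mu(\xi)^{j_i}$. A class with both signs contributes a strictly smaller factor unless $\sigma=2$. If $\xi$ is not uniform, then $(\EE\mu(\xi)^j)^{1/j}$ is strictly increasing in $j$. So $\PP[x\in V]=\beta_k$ only if $t=k$, or $t=0$ and $r=1$. If $\xi$ is uniform, then $\beta_k=q^{-k}$. This value is attained by $(1+o(1))(\sigma n^2/2)^k/k!$ subspaces with $r=k$, and there are $O(n^{2k-1})$ subspaces with $r<k$. In both cases $\PP[\mc H]$ has the claimed asymptotics.

It remains to show that $\{\corank M\ge k\}\setminus\mc H$ is negligible. Take $\eps\le1/k$ small in terms of $\xi$ and $k$. Corank greater than $k$ is negligible by Theorem~\ref{thm:main}, so assume that the corank is $k$. Since $\beta_k>e^{-2\lambda k}$, Proposition~\ref{prop:comp} shows that it is negligible for both kernels to consist of compressible vectors. By symmetry, we may assume that $\ker M$ contains an incompressible vector.

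By \eqref{eq:atypical} and Propositions \ref{prop:structure} and \ref{prop:uniform}, we may also assume that at most $\eps n/2$ rows are atypical, and that the row space $V$ satisfies $\PP[x\in\mc T\cap V]\le\vartheta$. Here $\vartheta=Ln^{3/2}q^{-n}$ if $\xi$ is uniform, and $\vartheta=e^{-(H-4\eps)n}$ otherwise. In particular, $V$ is thin.

Start with $\mc A$ equal to the set of atypical rows. While some vector of $\ker M^T$ has between $1$ and $\eps n/(2k)$ nonzero coordinates outside $\mc A$, add its support to $\mc A$. Each step raises the dimension $j$ of the space of vectors in $\ker M^T$ supported on $\mc A$, so at the end $|\mc A|\le\eps n$. The restriction of $\ker M^T$ to the complement of $\mc A$ has dimension $k-j$, and its nonzero vectors have more than $\eps n/(2k)$ nonzero coordinates. Choosing coordinates one at a time, we find $\Omega_{\eps,k}(n^{k-j})$ sets $\mc D$ of $k-j$ coordinates onto which this restriction projects bijectively. For each such $\mc D$, the rows in $\mc D$ are typical and the other rows span $V$.

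Suppose that the column space of $M_{\mc A}$, which has codimension $j$, is not elementary. Then $j\ge1$, and Lemma~\ref{lem:atom} lets us replace $\beta_j$ by $(1-c_j)\beta_j$ in \eqref{eq:count}. Since $c_j$ does not depend on $\eps$, this case is negligible.

Otherwise, all columns of $M$ lie in an elementary subspace $V'$ of codimension $j$ whose equations involve only coordinates in $\mc A$. As $\mc H$ fails, $j<k$. There are $O(n^{2j}\cdot n^{k-j})$ pairs $(V',\mc D)$ with $\mc D$ disjoint from the coordinates involved in $V'$. For a fixed pair, consider the event that the columns lie in $V'$, the rows outside $\mc D$ span a space $V$ with $\PP[x\in\mc T\cap V]\le\vartheta$, and the rows in $\mc D$ lie in $\mc T\cap V$. It has probability at most $\beta_j^n\vartheta^{k-j}$. In the present case it occurs for $\Omega_{\eps,k}(n^{k-j})$ pairs. By Markov's inequality, this case has probability
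\[O_{\eps,k}\Big(\sum_{j<k}n^{2j}\beta_j^n\vartheta^{k-j}\Big).\]
For uniform $\xi$ this is $O(n^{2k-1/2}q^{-kn})$. For nonuniform $\xi$, Jensen's inequality is strict and gives $e^{-H}<\beta_k^{1/k}$, so the bound is exponentially smaller than $\beta_k^n$. Both are negligible.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLR} E.~Ben-Sasson, S.~Lovett, and N.~Ron-Zewi, \emph{An additive combinatorics approach relating rank to communication complexity}, J. ACM \textbf{61} (2014).
\bibitem{BDL} A.~Bhowmick, Z.~Dvir, and S.~Lovett, \emph{New bounds for matching vector families}, SIAM J. Comput. \textbf{43} (2014).
\bibitem{BVW} J.~Bourgain, V.~H. Vu, and P.~M. Wood, \emph{On the singularity probability of discrete random matrices}, J. Funct. Anal. \textbf{258} (2010).
\bibitem{GGMT} W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.
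\bibitem{HSW} X.~Hu, Z.~Song, and X.~Wu, \emph{Sharp singularity asymptotics for discrete random matrices}, arXiv:2609.39463.
\bibitem{HKSS} Z.~Hunter, M.~Kwan, L.~Sauermann, and M.~Sawhney, \emph{On random matrices with large corank}, Int. Math. Res. Not. (2026), no.~12, rnag126.
\bibitem{JSS21} V.~Jain, A.~Sah, and M.~Sawhney, \emph{Singularity of discrete random matrices}, Geom. Funct. Anal. \textbf{31} (2021).
\bibitem{JSS22} V.~Jain, A.~Sah, and M.~Sawhney, \emph{Rank deficiency of random matrices}, Electron. Commun. Probab. \textbf{27} (2022), no.~14; arXiv:2103.02467.
\bibitem{KKS} J.~Kahn, J.~Koml\'os, and E.~Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. \textbf{8} (1995).
\bibitem{Kom} J.~Koml\'os, \emph{On the determinant of $(0,1)$ matrices}, Studia Sci. Math. Hungar. \textbf{2} (1967).
\bibitem{Liv} G.~V. Livshyts, \emph{The smallest singular value of heavy-tailed not necessarily i.i.d.\ random matrices via random rounding}, J. Anal. Math. \textbf{145} (2021).
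\bibitem{Odl} A.~M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988).
\bibitem{Pol} A.~R. Polavarapu, \emph{Exponential rank bounds for random matrices}, arXiv:2606.25204.
\bibitem{Rud} M.~Rudelson, \emph{A large deviation inequality for the rank of a random matrix}, Ann. Probab. \textbf{52} (2024).
\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008).
\bibitem{SW} Z.~Song and H.~Wang, \emph{Rank deficiency of Bernoulli random matrices for growing corank}, arXiv:2607.00495.
\bibitem{TVbook} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{TV} T.~Tao and V.~Vu, \emph{On the singularity probability of random Bernoulli matrices}, J. Amer. Math. Soc. \textbf{20} (2007).
\bibitem{Tik} K.~Tikhomirov, \emph{Singularity of random Bernoulli matrices}, Ann. of Math. \textbf{191} (2020).
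\bibitem{VWW} V.~H. Vu, M.~M. Wood, and P.~M. Wood, \emph{Mapping incidences}, J. Lond. Math. Soc. \textbf{84} (2011).
\end{thebibliography}

\end{document}
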